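\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Gibbs Structure of Stochastic Quantization]{The Gibbs Structure of
the Stochastic Quantization Equation on the Plane}
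\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $P(\Phi)_2$ stochastic quantization equation on $\R^2$, with any
number of components and at any temperature. We prove that its invariant
measures are exactly the tempered Gibbs measures of the Euclidean field theory,
and that all of them are reversible. Neither translation invariance nor
periodicity is assumed. We also prove that the law of an arbitrary solution
spends at most a fraction $O(1/\log T)$ of a time interval of length $T$ outside
a given neighborhood of the Gibbs measures. The proof uses the time-shifted
Girsanov method to bound the entropy of the solution in a square, relative to
the free field, by a constant times the area. The radial derivative of this
entropy controls the flux of free energy into the square, uniformly in the
ultraviolet cutoff. This carries the two-dimensional argument of Holley and
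Stroock over to the continuum.
\end{abstract}
\maketitle

\section{Introduction}

A confining gradient diffusion in finite dimensions has one stationary law, its
Gibbs measure. Any other law dissipates free energy, and the supply of free
energy is finite. In infinite volume the supply is infinite. A stationary state
could then dissipate forever in a bounded region, fed by a current coming from
far away. Whether this can happen is the classical question of whether
invariance implies the Gibbs property.

Here we answer that question for the stochastic quantization of the $P(\Phi)_2$
Euclidean field theories on the plane. The program of Parisi and Wu
\cite{PW81,JM85} proposes to obtain a field theory as the stationary state of a
Langevin equation. We show that in two dimensions the equation has no stationary
states besides the Gibbs states of the field theory. This includes critical
points and the regime of phase coexistence found in \cite{GJS75}.

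On a lattice the question has a long history. Holley \cite{Ho71} treated
translation invariant measures, for which the current through the boundary of a
large box is negligible compared with the dissipation inside it. Without a
spatial symmetry this comparison fails, and the dimension matters. Holley and
Stroock \cite{HS77} proved that in dimensions one and two every stationary
measure of a stochastic Ising model is Gibbs. Their argument was extended to
lattice diffusions in \cite{HS81,Fr82,BRW04} and to time-periodic laws in
\cite{JK23}. A deterministic counterpart, with logarithmic rates in dimension
two, is due to Gallay and Slijep\v{c}evi\'c \cite{GS15}. The lattice proofs work
at a fixed lattice spacing, and their bounds on the entropy and on the boundary
terms degenerate in the continuum limit.

In the continuum, the equation was solved in \cite{AR91,DD03}, and globally on
the plane from general initial data in \cite{MW17}. The passage from Gibbs
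measures to reversible dynamics is well understood through Dirichlet forms
\cite{AR91,AKR97,RZZ17}. The results we know of that describe \emph{all}
invariant measures on the plane do so by proving that there is only one.
Bauerschmidt, Dagallier and Weber \cite{BDW25} prove uniqueness for scalar
$\Phi^4_2$ when the susceptibility is finite; see also \cite{DHYZ25} for a
perturbative result in three dimensions. The authors of \cite{BDW25} expect that
Gibbs states and invariant measures coincide in two dimensions in general. The
case without spatial symmetry is delicate even for non-singular equations on the
line. In their recent study of such equations, Bignamini, De Vecchi and
Villanueva Mariz \cite{BDV26} leave open whether an invariant measure with no
spatial period must be reversible when several Gibbs measures coexist.

Our starting point is the time-shifted Girsanov method of Mattingly and Suidan
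\cite{MS05}, in the form developed for the singular Burgers equation by
Mattingly, Romito and Su \cite{MRS21}. It compares a nonlinear equation with a
linear one at a fixed time, when the drift is too rough for a comparison on
path-space. The method has since been extended to the Navier--Stokes equations
\cite{CHT25}. It also underlies the entropy bound for $\Phi^4_2$ on a torus in
\cite{BDW25}, where a crude bound is enough because a log-Sobolev inequality is
available. No such inequality holds uniformly in the volume in our setting. We
need an entropy bound which is local and of exactly the order of the area, and
we use it for a different purpose, namely to control the current at the
boundary.

\vspace{1em}
\noindent\textbf{Outline of Paper: }
Section~\ref{sec:main} states the results and Section~\ref{sec:ideas} explains
the argument informally. Section~\ref{sec:prelim} introduces the norms and the
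lattice approximation. The entropy bound is proved in Section~\ref{sec:TSG} and
the bound on the dissipation in Section~\ref{sec:free}. In
Section~\ref{sec:gibbs} we deduce the main theorems, and
Section~\ref{sec:discussion} records what remains open. The appendices contain
the estimates on Wick powers (Appendix~\ref{app:gauss}) and the a priori bounds,
uniqueness and convergence for the equation (Appendix~\ref{app:pde}).

\section{Main Result}\label{sec:main}

Fix $N\ge1$ and a polynomial $P\colon\R^N\to\R$ of even degree $n+1\ge4$. We
assume only that its homogeneous part $P_*$ of top degree is positive away from
the origin. With $A=1-\Delta$, consider
\begin{equation}\label{eq:SQ}
 d\phi_t=-\big(A\phi_t+\wick{\nabla P(\phi_t)}\big)\,dt+\sqrt2\,dW_t
 \qquad\text{on }\R^2 .
\end{equation}
Here $W$ is a two-sided cylindrical Wiener process on $L^2(\R^2;\R^N)$ with
respect to a filtration $(\mathcal F_t)$. The state space is
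$H^{-1}_{\rm loc}(\R^2;\R^N)$, and probability measures on it carry the weak
topology. Let $\gamma$ be the centered Gaussian measure with covariance
$A^{-1}$. It is the law at each time of
\[
 Z_t=\sqrt2\int_{-\infty}^te^{-(t-s)A}\,dW_s .
\]

Set $\kappa=1/(2n-2)\le\frac14$. Let $\varrho_m$ be a smooth compactly supported
mollifier at scale $2^{-m}$, and let $c_m$ be the variance of one component of
$\varrho_m*\phi$ under $\gamma$. For a multi-index $k\in\mathbb N_0^N$, let
$\mathrm{He}_k(\cdot\,;c)$ be the Hermite polynomial with variance $c$, and put
\[
 \wick{\phi^k}=\lim_{m\to\infty}\mathrm{He}_k(\varrho_m*\phi;c_m).
\]
Let $\mathcal W$ be the Borel set of $\phi$ for which this limit exists in the
Besov--H\"older space $\mathcal C^{-\kappa}_{\rm loc}$ for all $|k|\le n+1$. Wick
ordering is extended linearly to polynomials $Q$ of degree at most $n+1$. If
$\phi\in\mathcal W$ and $v$ is locally Lipschitz, then $\phi+v\in\mathcal W$ and
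\begin{equation}\label{eq:binom}
 \wick{Q(\phi+v)}=\sum_k\frac{1}{k!}\,\partial^kQ(v)\,\wick{\phi^k}.
\end{equation}
It is standard that almost surely $Z_t\in\mathcal W$ for all $t$, with Wick powers
which are continuous in time and have all moments in
$\mathcal C^{-\kappa}_{\rm loc}$; see \cite{DD03,MW17,RZZ17}.

\begin{definition}\label{def:sol}
A \textsc{solution} of \eqref{eq:SQ} is an adapted process $\phi_t=Z_t+v_t$,
$t>0$, with the following properties almost surely. The function $v$ is
continuous and locally Lipschitz in space, $|v|+|\nabla v|$ grows at most
polynomially in space, locally uniformly in $t>0$, and
\begin{equation}\label{eq:v}
 (\partial_t+A)v=-\wick{\nabla P(Z+v)}
\end{equation}
in the sense of distributions. We write $\nu_t=\Law(\phi_t)$. A probability
measure $\nu$ is \textsc{invariant} if $\nu_t=\nu$ for all $t>0$ for some
solution.
\end{definition}

No condition is imposed at $t=0$. In particular, the solutions of
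\cite{MW17,BDW25} are solutions in this sense, since the Lipschitz bound follows
from their mild formulation and \eqref{eq:heat3} below. A different convention
for Wick ordering changes only the lower coefficients of $P$.

For an open square $\Lambda$, let $\Bc_\Lambda$ be the $\sigma$-algebra generated
by $\langle\phi,g\rangle$ with $g\in C_c^\infty(\Lambda)$. Let
$V_\Lambda=\int_\Lambda\wick{P(\phi)}\,dx$, which is a $\Bc_\Lambda$-measurable
element of $L^2(\gamma)$. Let $\Bc_{\Lambda^c}$ be the $\gamma$-complete
$\sigma$-algebra generated by the Gaussian variables $\langle\phi,g\rangle$ with
$g\in H^{-1}$ supported in $\Lambda^c$. For $z\in\Z^2$, we write $[\,\cdot\,]_z$
for the $\mathcal C^{-\kappa}$ seminorm near $z$ defined in \eqref{eq:neg}. We use
the Dobrushin--Lanford--Ruelle condition in terms of local densities, as in
Guerra, Rosen and Simon \cite{GRS75}.

\begin{definition}\label{def:gibbs}
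A probability measure $\nu$ is \textsc{Gibbs} if, for all open squares with
$\overline\Lambda\subset\Lambda'$, the restriction of $\nu$ to $\Bc_{\Lambda'}$
has a density $\rho$ with respect to $\gamma$, and $e^{V_\Lambda}\rho$ is
$\Bc_{\Lambda^c}$-measurable. A measure with $\nu(\mathcal W)=1$ is
\textsc{tempered} if $\sup_z\int[\wick{\phi^k}]_z^p\,d\nu<\infty$ for all
$p<\infty$ and $|k|\le n+1$. We denote the set of tempered Gibbs measures by
$\Gc$.
\end{definition}

\begin{theorem}\label{thm:main}
A probability measure is invariant for \eqref{eq:SQ} if and only if it belongs to
$\Gc$. Moreover, every solution whose law $\nu_t$ does not depend on $t$ is
reversible: for $0<a<b$, the processes $(\phi_t)_{t\in[a,b]}$ and
$(\phi_{a+b-t})_{t\in[a,b]}$ have the same law.
\end{theorem}

The main implication follows from an estimate which holds for all solutions. A
\emph{cylinder function} based in $\Lambda$ is a function
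$F(\phi)=\Phi(\langle\phi,g_1\rangle,\dots,\langle\phi,g_m\rangle)$ with
$\Phi\in C_b^1$ and $g_i\in C_c^\infty(\Lambda;\R^N)$. For
$h\in C_c^\infty(\R^2;\R^N)$ and tempered $\nu$, put
\[
 \beta_h(\phi)=\langle\phi,Ah\rangle+\langle\wick{\nabla P(\phi)},h\rangle,
 \qquad
 D_\nu(F,h)=\int(\partial_hF-F\beta_h)\,d\nu .
\]
Thus $D_\nu$ is the error in the Dyson--Schwinger equations of the field theory.

\begin{theorem}\label{thm:rate}
There is a constant $C$, depending only on $P$, such that the following holds for
every solution and every $s\ge3$. If $R\ge1$, $T\ge(2R)^5$, $F$ is based in
$(-R,R)^2$ and $h$ is supported there, then
\begin{equation}\label{eq:rate}
 \frac1T\int_s^{s+T}|D_{\nu_t}(F,h)|^2\,dt
 \le\frac{C}{\log T}\,\|F\|_\infty^2\|h\|_{L^2}^2 .
\end{equation}
For every open set of probability measures $O\supset\Gc$ there is a constant
$C_O$, independent of the solution and of $s\ge3$, such that for $T\ge2$,
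\begin{equation}\label{eq:occupation}
 \big|\{t\in[s,s+T]:\nu_t\notin O\}\big|\le C_O\,\frac{T}{\log T}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
The set $\Gc$ is not empty, and \eqref{eq:SQ} has a unique invariant measure if
and only if $\Gc$ has one element. For any bounded metric $d$ inducing the weak
topology, $\frac1T\int_0^Td(\nu_t,\Gc)\,dt\to0$ as $T\to\infty$, uniformly over
all solutions. If $t\mapsto\nu_t$ is periodic, then it is constant.
\end{corollary}

\section{Central ideas in Theorem~\ref{thm:main}}\label{sec:ideas}

This section is informal and is not used in the proofs.

\subsection{The flux of free energy}
Restrict $\nu_t$ to the square $[-R,R]^2$. Let $H_R$ be the entropy of this
restriction relative to $\gamma$, let $\mathcal E_R$ be its free energy, and let
$I_R$ be its rate of dissipation. Both $H_R$ and $I_R$ increase with $R$. The
free energy changes by $-I_R$ plus a flux through the boundary.

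The flux is a product of two factors. One is the thermodynamic force at the
boundary, whose square is controlled by $\partial_RI_R$. The other comes from
the normal derivative of the field, which is far too rough to be estimated
directly. However, only the difference between its conditional means under
$\nu_t$ and under $\gamma$ appears. Shifting the mean of a Gaussian costs
entropy, so the square of this factor is controlled by $\partial_RH_R$. We will
obtain
\begin{equation}\label{eq:informal}
 I_R\le-\partial_t\mathcal E_R+2\sqrt{\partial_RI_R\;\partial_RH_R}\,.
\end{equation}
In a stationary state with $I_{R_0}>0$, this gives
\[
 \frac1{I_{R_0}}\ge\frac14\int_{R_0}^\infty\frac{dR}{\partial_RH_R}.
\]
If $H_R\lesssim R^2$, the integral diverges, which is a contradiction. The
divergence is only logarithmic, so a bound $H_R\lesssim R^{2+\delta}$ would be of
no use.

\subsection{The role of the time shift}
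Girsanov's theorem bounds the entropy on path-space by the squared $L^2$ norm of
the drift. That norm is infinite for $\wick{\nabla P(\phi)}$. Following
\cite{MS05,MRS21}, we postpone the forcing at time $s$ to time $(s+t)/2$ and let
the heat flow act on it in between. This leaves the field at time $t$ unchanged.
The cost becomes $\int_{t-1}^t(t-s)^{-\kappa}ds$ per unit area, which is finite.
We apply this to a version of $v$ which is cut off in space and time. The cost is
then proportional to the area of the square and does not depend on the initial
condition.

\section{Preliminaries}\label{sec:prelim}

We will prove \eqref{eq:informal} on a lattice, where the computation is exact,
with constants that do not depend on the spacing. We write $a\lesssim b$ if
$a\le Cb$ with a constant independent of the spacing and of the solution.

\subsection{Function spaces and basic estimates}
For $\eps=2^{-m}$ with $m\ge4$, let $\T_\eps=\eps\Z^2/(2\eps^{-1}\Z^2)$.
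Functions on $\T_\eps$ are viewed as periodic functions on $\eps\Z^2$, and also
as functions on $\R^2$ which are constant on the cells $x+[0,\eps)^2$. On the
lattice, $\nabla$ is the forward difference quotient, $\Delta$ is the five-point
Laplacian, and integrals are sums with weight $\eps^2$. The value $\eps=0$ refers
to the plane.

For $z\in\Z^2$, put $B_z=z+[-2,2)^2$, $\langle z\rangle=1+|z|$ and
\[
 \|a\|_z=\sup_{|x-z|\le4}\big(|a(x)|+|\nabla a(x)|\big).
\]
Let $[Y]_z$ be the smallest constant such that
\begin{equation}\label{eq:neg}
 |\langle Y,\psi\rangle|\le[Y]_z\,r^{-\kappa}
 \big(\|\psi\|_{L^1}+r\|\nabla\psi\|_{L^1}\big)
\end{equation}
for all $r\in(0,1]$ and all test functions $\psi$ supported in $B_z$. When
$\eps=0$, these seminorms generate the topology of
$\mathcal C^{-\kappa}_{\rm loc}$. The definition and the Leibniz rule give
\begin{equation}\label{eq:product}
 [a]_z\le\|a\|_{L^\infty(B_z)},\qquad [aY]_z\lesssim\|a\|_z[Y]_z .
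\end{equation}

\begin{lemma}\label{lem:heat}
Let $t\in(0,1]$. If $a$ is supported in $B_z$ and $i\in\{0,1\}$, then on $\R^2$
and on $\eps\Z^2$,
\begin{equation}\label{eq:heat1}
 \|\nabla^ie^{t\Delta}(aY)\|_\infty\lesssim t^{-\frac{i+\kappa}2}
 \big(\|a\|_\infty+\sqrt t\,\|\nabla a\|_\infty\big)[Y]_z .
\end{equation}
On $\T_\eps$, summing over the integer points of the torus,
\begin{equation}\label{eq:heat2}
 \|e^{t\Delta}Y\|_{L^2}^2\lesssim t^{-\kappa}\sum_z[Y]_z^2 .
\end{equation}
On $\R^2$,
\begin{equation}\label{eq:heat3}
 \|e^{t\Delta}Y\|_z\lesssim t^{-\frac{1+\kappa}2}\sum_{z'}e^{-3|z-z'|}[Y]_{z'} .
\end{equation}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:heat}]
We always take $r=\sqrt t$ in \eqref{eq:neg}. The heat kernel satisfies
$\|\nabla^ip_t\|_{L^1}\lesssim t^{-i/2}$ for $i\le2$. Choosing
$\psi=a\nabla^ip_t(x-\cdot)$ gives \eqref{eq:heat1}. Let $(\chi_z)$ be a smooth
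partition of unity by translates, subordinate to $(B_z)$. The same choice with
$a=\chi_{z'}$, and the Gaussian decay of $p_t$, give \eqref{eq:heat3}. Finally,
writing $\langle Y,e^{t\Delta}\psi\rangle=\sum_z\langle
Y,\chi_ze^{t\Delta}\psi\rangle$ and using Cauchy--Schwarz,
\[
 |\langle Y,e^{t\Delta}\psi\rangle|\lesssim t^{-\frac\kappa2}
 \Big(\sum_z[Y]_z^2\Big)^{\frac12}
 \big(\|e^{t\Delta}\psi\|_{L^2}+\sqrt t\,\|\nabla e^{t\Delta}\psi\|_{L^2}\big).
\]
The last factor is $\lesssim\|\psi\|_{L^2}$, which proves \eqref{eq:heat2}.
\end{proof}

\subsection{The lattice equation}
Let $W^\eps$ consist of the averages of $W$ over the cells in
$[-\eps^{-1},\eps^{-1})^2$. It is a standard Wiener process in
$L^2(\T_\eps;\R^N)$. Define $Z^\eps$ from $W^\eps$ in the same way as $Z$, and let
$\gamma^\eps$ be its law at a fixed time. On the lattice, Wick powers are the
Hermite polynomials whose variance is that of one component of $Z^\eps_t(x)$.

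With these conventions, \eqref{eq:SQ} on $\T_\eps$ is the gradient diffusion with
generator and potential
\begin{gather}
 \mathcal L=\eps^{-2}\sum_x(\partial_x-\partial_xU)\cdot\partial_x,
 \label{eq:gen}\\
 U(\phi)=\frac12\sum_{\{x,y\}}|\phi_x-\phi_y|^2
 +\eps^2\sum_x\Big(\frac12|\phi_x|^2+\wick{P(\phi_x)}\Big).\label{eq:U}
\end{gather}
Here $\partial_x$ is the gradient in the variable $\phi_x\in\R^N$, and the first
sum in \eqref{eq:U} is over edges. Since the top-degree part of $U$ is positive
definite, there is a global solution $\phi^\eps=Z^\eps+v^\eps$ for every
$\mathcal F_0$-measurable initial value, and $v^\eps$ solves \eqref{eq:v}. We
write $Y_k^\eps=\wick{(Z^\eps)^k}$ and $Y_k=Y_k^0=\wick{Z^k}$.

\subsection{Regularity of solutions}
The next three statements are of a familiar kind. We need them for general
vector-valued $P$ and uniformly in $\eps$, so we prove them in the appendices.
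Throughout, $|k|\le n+1$ and $p<\infty$.

\begin{proposition}[Wick powers]\label{prop:gauss}
We have $\sup_{\eps,t,z}\EE[Y_k^\eps(t)]_z^p<\infty$. For
$\psi\in C_c^\infty(\R^2)$, $\langle Y_k^\eps(t),\psi\rangle\to\langle
Y_k(t),\psi\rangle$ in $L^2(\Omega)$ as $\eps\to0$, uniformly in $t$.
\end{proposition}

\begin{proposition}[Uniform moments]\label{prop:moments}
For $t_0>0$ there is $C=C(P,p,t_0)$ such that every solution, on the plane or on
$\T_\eps$, satisfies $\EE\|v_t\|_z^p+\EE[\wick{\phi_t^k}]_z^p\le C$ for all $z$
and all $t\ge t_0$.
\end{proposition}

\begin{proposition}[Uniqueness and approximation]\label{prop:approx}
Let $v_0$ be $\mathcal F_0$-measurable with $\sup_z\EE\|v_0\|_z^p<\infty$ for all
$p$. There is exactly one solution for which the conditions of
Definition~\ref{def:sol} hold up to $t=0$ with initial value $v_0$. Its law is
determined by that of $(v_0,W)$. There are lattice solutions $\phi^\eps$ such
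that, for all $t>0$ and $\psi\in C_c^\infty(\R^2)$,
\[
 \langle\wick{(\phi_t^\eps)^k},\psi\rangle\longrightarrow
 \langle\wick{\phi_t^k},\psi\rangle\qquad\text{in }L^p(\Omega).
\]
\end{proposition}

By Proposition~\ref{prop:moments}, Proposition~\ref{prop:approx} applies to any
solution once the origin of time is moved to some $t_0>0$.

\section{Entropy from the Time-Shifted Girsanov Method}\label{sec:TSG}

We write $H(\cdot\mid\cdot)$ for relative entropy. The following lemma is the
time shift of \cite{MS05,MRS21}, stated as an entropy inequality.

\begin{lemma}[Time-shifted Girsanov, entropy form]\label{lem:TSG}
Let $b$ be a progressively measurable process in $L^2(\T_\eps;\R^N)$, and let
$X=Z^\eps_t+\int_{t-1}^te^{-(t-s)A}b_s\,ds$. Then
\[
 H\big(\Law(X)\mid\gamma^\eps\big)\le
 \frac12\,\EE\int_{t-1}^t\big\|e^{-\frac12(t-s)A}b_s\big\|_{L^2}^2\,ds .
\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:TSG}]
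Put $\widetilde b_u=2\,\mathbf 1_{[t-\frac12,t]}(u)\,e^{-(t-u)A}b_{2u-t}$. This
process is adapted, because $2u-t\le u$. The substitution $s=2u-t$ shows that
\[
 X=e^{-A}Z^\eps_{t-1}+\sqrt2\int_{t-1}^te^{-(t-u)A}\,d\widetilde W_u,
 \qquad
 \widetilde W_u=W_u^\eps-W_{t-1}^\eps+\frac1{\sqrt2}\int_{t-1}^u\widetilde b_r\,dr .
\]
The law of a Brownian motion plus an adapted drift has entropy, relative to
Wiener measure, at most half the expected energy of the drift. This is
F\"ollmer's consequence of Girsanov's theorem; see \cite{Le13}. We apply it
conditionally on $Z^\eps_{t-1}$. The pair $(Z_{t-1}^\eps,\widetilde W)$ then has
entropy at most $\frac14\EE\int\|\widetilde b_u\|_{L^2}^2\,du$ relative to the
product of $\gamma^\eps$ and Wiener measure. The map displayed above sends this
product measure to $\gamma^\eps$, and entropy does not increase under a
measurable map. Substituting $s=2u-t$ once more gives the stated bound.
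\end{proof}

For $R\in\eps\mathbb N$ with $R\le\frac1{2\eps}$, let
$\Lambda_R=[-R,R]^2\cap\eps\Z^2$, and let $\Bc_R$ be generated by
$(\phi_x)_{x\in\Lambda_R}$. For a lattice solution with laws $\nu^\eps_t$, define
\[
 H_R(t)=H\big(\nu^\eps_t|_{\Bc_R}\mid\gamma^\eps|_{\Bc_R}\big),\qquad
 V_R(\phi)=\eps^2\sum_{x\in\Lambda_R}\wick{P(\phi_x)} .
\]

\begin{proposition}[The entropy is of the order of the area]\label{prop:entropy}
There is $C_0=C_0(P)$ such that for every lattice solution, $t\ge2$ and
$1\le R\le\frac1{2\eps}$,
\[
 H_R(t)\le C_0R^2\qquad\text{and}\qquad\EE|V_R(\phi^\eps_t)|\le C_0R^2 .
\]
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $\chi$ equal $1$ on $\Lambda_R$ and $0$ outside $\Lambda_{R+1}$, with first
and second derivatives bounded independently of $R$ and $\eps$. For
$s\in[t-1,t]$, put $\theta_s=s-t+1$ and $y_s=\theta_s\chi v_s^\eps$. Then
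$y_{t-1}=0$ and $(\partial_s+A)y=b$, where
\[
 b_s=\chi v_s^\eps-\theta_s[\Delta,\chi]v_s^\eps
 -\theta_s\chi\,\wick{\nabla P(\phi^\eps_s)} .
\]
The commutator involves only $v^\eps$ and $\nabla v^\eps$. Hence
\eqref{eq:product} and Proposition~\ref{prop:moments} give
$\EE[b_s]_z^2\lesssim1$, and $[b_s]_z$ vanishes except at $O(R^2)$ points $z$ of
the torus. Since $Z^\eps_t+y_t=\phi^\eps_t$ on $\Lambda_R$, Lemma~\ref{lem:TSG}
and \eqref{eq:heat2} yield
\[
 H_R(t)\lesssim R^2\int_{t-1}^t(t-s)^{-\kappa}\,ds\lesssim R^2 .
\]
For the second bound, apply \eqref{eq:neg} with $r=1$ to the $O(R^2)$ nonzero
functions $\psi=\chi_z\mathbf 1_{\Lambda_R}$. Each of them satisfies
$\|\psi\|_{L^1}+\|\nabla\psi\|_{L^1}\lesssim1$, so
Proposition~\ref{prop:moments} applies.
\end{proof}

\begin{corollary}\label{cor:entropy}
For every solution on the plane, $t\ge3$, $R\in\mathbb N$ and $\Lambda=(-R,R)^2$,
\begin{equation}\label{eq:entropyCont}
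 H\big(\nu_t|_{\Bc_\Lambda}\mid\gamma|_{\Bc_\Lambda}\big)\le C_0R^2 .
\end{equation}
\end{corollary}
\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
Start the approximation of Proposition~\ref{prop:approx} at time $1$. For
$g_1,\dots,g_m\in C_c^\infty(\Lambda)$, the laws of $(\langle\phi,g_i\rangle)_i$
under $\nu_t^\eps$ and $\gamma^\eps$ converge to those under $\nu_t$ and
$\gamma$. Relative entropy is jointly lower semicontinuous, so the bound holds on
the $\sigma$-algebra generated by these variables. Now let these
$\sigma$-algebras increase to $\Bc_\Lambda$.
\end{proof}

\section{The Local Free Energy}\label{sec:free}

In this section we fix a lattice solution and drop $\eps$ from $\nu_t^\eps$ and
$\gamma^\eps$. Let $\mu$ be the probability measure proportional to
$e^{-U}d\phi$, and let $f_t=d\nu_t/d\mu$.

We need one qualitative fact, due to Davies and Simon \cite{DS84}. If the
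potential of a Schr\"odinger operator is continuous and comparable at infinity to
$|\phi|^a$ with $a>2$, then at each positive time the kernel of its ground state
transform, relative to the invariant measure, lies between two positive
constants. Up to the factor $\eps^{-2}$, $\mathcal L$ is such a transform, with
potential $\frac14|\nabla U|^2-\frac12\Delta U$ and $a=2n$. Therefore $f_t$ is
bounded above and below by positive constants for $t\ge1$. These constants depend
on $\eps$ and enter no estimate. By the spectral theorem, $t\mapsto f_t$ is
smooth for $t>1$ with values in the $L^2(\mu)$-domain of $\mathcal L$.

Define the force, its local projection, the dissipation and the free energy by
\begin{gather*}
 j_x=\partial_x\log f_t,\qquad j_x^R=\EE_{\nu_t}[j_x\mid\Bc_R],\\
 I_R(t)=\eps^{-2}\sum_{x\in\Lambda_R}\EE_{\nu_t}|j_x^R|^2,\qquad
 \mathcal E_R(t)=H_R(t)+\EE_{\nu_t}V_R .
\end{gather*}
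Jensen's inequality gives $\EE_{\nu_t}|j_x^{R-\eps}|^2\le\EE_{\nu_t}|j_x^R|^2$.
Thus $I_R$ is nondecreasing in $R$, and
\begin{equation}\label{eq:layer}
 \eps^{-2}\sum_{x\in\Lambda_R\setminus\Lambda_{R-\eps}}\EE_{\nu_t}|j_x^R|^2
 \le I_R-I_{R-\eps}.
\end{equation}

\subsection{The flux through the boundary}

\begin{proposition}[Flux inequality]\label{prop:flux}
For $t>1$ and $1\le R\le\frac1{2\eps}-\eps$,
\[
 I_R\le-\frac{d}{dt}\mathcal E_R
 +\frac2\eps\,(I_R-I_{R-\eps})^{\frac12}(H_{R+\eps}-H_R)^{\frac12}.
\]
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:flux}]
Let $\rho_R$ be the density of $\nu_t$ with respect to $\gamma$ on $\Bc_R$, and
put $\ell=\log\rho_R+V_R$, so that $\mathcal E_R=\EE_{\nu_t}\ell$. With
$V^{\rm out}=\eps^2\sum_{x\notin\Lambda_R}\wick{P(\phi_x)}$ and a normalizing
constant $c$,
\begin{equation}\label{eq:ell}
 e^{\ell}=c\,\EE_\gamma\big[f_te^{-V^{\rm out}}\mid\Bc_R\big].
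\end{equation}
By \eqref{eq:U}, for $x\in\Lambda_R$ the logarithmic derivative in $\phi_x$ of the
conditional density of $\gamma$ given $\Bc_R$ is
$\sum_{y\sim x,\,y\notin\Lambda_R}(\phi_y-\EE_\gamma[\phi_y\mid\Bc_R])$.
Differentiating \eqref{eq:ell} therefore gives
\[
 \partial_x\ell=j_x^R+m_x,\qquad
 m_x=\sum_{y\sim x,\,y\notin\Lambda_R}d_y,\qquad
 d_y=\EE_{\nu_t}[\phi_y\mid\Bc_R]-\EE_\gamma[\phi_y\mid\Bc_R].
\]
In particular $\partial_x\ell\in L^2(\mu)$. Also $\ell$ is bounded above, and by
Jensen's inequality it is bounded below by a polynomial. So $\ell$ is in the form
domain of $\mathcal L$.

The function $\ell-\log\EE_\mu[f_t\mid\Bc_R]$ does not depend on $t$. We may thus
differentiate $\mathcal E_R=\int\ell f_t\,d\mu$ in time, and the term containing
$\partial_t\ell$ equals $\int\partial_tf_t\,d\mu=0$. Using \eqref{eq:gen} and the
$\Bc_R$-measurability of $\ell$, we get
\begin{equation}\label{eq:balance}
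 \frac{d}{dt}\mathcal E_R=\int\ell\,\mathcal Lf_t\,d\mu
 =-\eps^{-2}\sum_{x\in\Lambda_R}\EE_{\nu_t}[j_x\cdot\partial_x\ell]
 =-I_R-\eps^{-2}\sum_{x\in\Lambda_R}\EE_{\nu_t}[j_x^R\cdot m_x].
\end{equation}

It remains to estimate $m$. Let $\Gamma\subset\Lambda_{R+\eps}$ be the set of
sites outside $\Lambda_R$ which are adjacent to it. Under
$\gamma(\,\cdot\mid\Bc_R)$, the field outside $\Lambda_R$ is Gaussian. Its inverse
covariance dominates the quadratic form $\sum_{y\in\Gamma}|\phi_y|^2$, which is
the contribution to \eqref{eq:U} of the edges leaving $\Lambda_R$. Hence the
conditional covariance of $\phi_\Gamma=(\phi_y)_{y\in\Gamma}$ is at most the
identity. Let $\mathfrak h$ be the relative entropy of the conditional law of
$\phi_\Gamma$ under $\nu_t$ with respect to its conditional law under $\gamma$.
For any $a\in(\R^N)^\Gamma$, the entropy inequality gives
$a\cdot d\le\mathfrak h+\frac12|a|^2$. Taking $a=d$, we find
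$|d|^2\le2\mathfrak h$. The chain rule for entropy gives
$\EE_{\nu_t}\mathfrak h\le H_{R+\eps}-H_R$.

Each $y\in\Gamma$ has one neighbor in $\Lambda_R$, and each $x\in\Lambda_R$ has at
most two neighbors in $\Gamma$. Consequently
\begin{equation}\label{eq:m}
 \sum_{x\in\Lambda_R}\EE_{\nu_t}|m_x|^2\le2\,\EE_{\nu_t}|d|^2\le4(H_{R+\eps}-H_R).
\end{equation}
Since $m_x=0$ on $\Lambda_{R-\eps}$, the result follows from \eqref{eq:balance},
Cauchy--Schwarz, \eqref{eq:layer} and \eqref{eq:m}.
\end{proof}

\begin{remark}[The choice of reference measure]
The free energy $\mathcal E_R$ contains only the interaction inside $\Lambda_R$.
With the entropy relative to a marginal of $\mu$ in its place, \eqref{eq:m} would
require concentration bounds for the conditional laws of $\mu$, which are not
available at a general temperature. With our choice the conditional law is
Gaussian, and $P$ does not appear in the flux.
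\end{remark}

\subsection{Summing over the layers}

\begin{proposition}[Decay of the dissipation]\label{prop:decay}
Let $J\ge1$ be an integer, $T\ge2^{5J}$, $s\ge2$ and $4^J+1\le\frac1{2\eps}$. Then
\[
 \frac1T\int_s^{s+T}I_{2^J}(t)\,dt\le\frac{144\,C_0}{J}.
\]
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Denote averages over $[s,s+T]$ by a bar. By Proposition~\ref{prop:entropy},
$-C_0R^2\le\mathcal E_R\le2C_0R^2$. Average Proposition~\ref{prop:flux} and use
Cauchy--Schwarz in time. For $2^J<R\le4^J$ we have $R^2/T\le2^{-J}$, and so
\[
 \bar I_R\le3C_02^{-J}+\frac2\eps\,(\bar I_R-\bar I_{R-\eps})^{\frac12}
 (\bar H_{R+\eps}-\bar H_R)^{\frac12}.
\]
If $\bar I_{2^J}\le6C_02^{-J}$, we are done. Otherwise the first term on the right
is at most $\bar I_R/2$, by monotonicity. Both increments are then positive, and
\[
 \frac1{\bar I_{R-\eps}}-\frac1{\bar I_R}
 \ge\frac{\bar I_R-\bar I_{R-\eps}}{\bar I_R^2}
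 \ge\frac{\eps^2}{16\,(\bar H_{R+\eps}-\bar H_R)} .
\]
Let $J\le i<2J$. There are $2^i/\eps$ values of $R$ in $(2^i,2^{i+1}]$. The
corresponding increments of $\bar H$ add up to at most
$\bar H_{2^{i+1}+\eps}\le9C_04^i$. By Cauchy--Schwarz, their reciprocals add up to
at least $1/(9C_0\eps^2)$. Summing over $R$ and then over the $J$ values of $i$
gives $1/\bar I_{2^J}\ge J/(144C_0)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:rate}]
Let $J=\lfloor\frac15\log_2T\rfloor$. Then $J\ge1$, $2^J\ge R$ and
$J\gtrsim\log T$. Start the approximation of Proposition~\ref{prop:approx} at time
$1$, and let $h^\eps$ consist of the cell averages of $h$. The lattice version of
$\beta_h$ is
\[
 \partial_{h^\eps}U=\langle\phi,Ah^\eps\rangle
 +\langle\wick{\nabla P(\phi)},h^\eps\rangle .
\]
The function $F$ is $\Bc_{2^J}$-measurable and $h^\eps$ is supported in
$\Lambda_{2^J}$. Integration by parts under $\mu$ gives
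\[
 D^\eps_t:=\int(\partial_{h^\eps}F-F\,\partial_{h^\eps}U)f_t\,d\mu
 =-\EE_{\nu^\eps_t}\Big[F\sum_xh^\eps_x\cdot j_x^{2^J}\Big].
\]
Hence $|D_t^\eps|^2\le\|F\|_\infty^2\|h\|_{L^2}^2I_{2^J}(t)$. The finite difference
Laplacian of $h$ converges to $\Delta h$ in $C^1$, so
Propositions~\ref{prop:moments} and~\ref{prop:approx} show that
$D_t^\eps\to D_{\nu_t}(F,h)$ for each $t>1$. We conclude by
Proposition~\ref{prop:decay} and Fatou's lemma.
\end{proof}

\section{Gibbs Measures and Reversibility}\label{sec:gibbs}

The two statements in this section are versions of classical results
\cite{AR91,AKR97,RZZ17}. We prove them so that they apply to our class of
measures and to our notion of solution.

\subsection{Integration by parts and the Gibbs property}
For $\phi\in\mathcal W$ and $h\in C_c^\infty$, the change of energy under the shift
by $h$ is
\[
 U_h(\phi)=\langle\phi,Ah\rangle+\tfrac12\langle h,Ah\rangle
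 +\int\big(\wick{P(\phi+h)}-\wick{P(\phi)}\big)dx .
\]
It satisfies $U_{h+h'}(\phi)=U_h(\phi)+U_{h'}(\phi+h)$ and
$\frac{d}{ds}U_{sh}|_{s=0}=\beta_h$. Given $L^2$-orthonormal functions
$e_1,\dots,e_m\in C_c^\infty$, we write $\phi=\phi^\perp+a\cdot e$ with
$a_i=\langle\phi,e_i\rangle$. By \eqref{eq:binom},
$a\mapsto U_{a\cdot e}(\phi^\perp)$ is a polynomial whose top-degree part
$\int P_*(a\cdot e)\,dx$ is positive definite.

\begin{lemma}\label{lem:DLR}
Let $\nu$ be tempered and absolutely continuous with respect to $\gamma$ on each
$\Bc_\Lambda$. The following are equivalent.
\begin{enumerate}
\item $D_\nu(F,h)=0$ for all cylinder functions $F$ and all $h\in C_c^\infty$.
\item For all $e_1,\dots,e_m$ as above, the conditional law of $a$ given
$\phi^\perp$ is proportional to $\exp(-U_{a\cdot e}(\phi^\perp))\,da$.
\item $\int F(\phi-h)\,d\nu=\int Fe^{-U_h}d\nu$ for all $h\in C_c^\infty$ and all
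measurable $F\ge0$.
\item $\nu$ is Gibbs.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:DLR}]
Let $\lambda$ be the conditional law of $a$ multiplied by
$\exp(U_{a\cdot e}(\phi^\perp))$. It is a Radon measure on $\R^m$, and (2) says
that it is almost surely a multiple of Lebesgue measure. Apply (1) to
$F=G(\phi^\perp)\zeta(a)$, with $G$ a cylinder function and $\zeta$ in a countable
dense subset of $C_c^\infty(\R^m)$. This shows that the distributional gradient of
$\lambda$ vanishes almost surely, which is (2). Integrating by parts in $a$ gives
the converse. Similarly, (3) implies that $\lambda$ is almost surely invariant
under rational translations, which gives (2), and (2) implies (3) by a change of
variables.

Now let $\Lambda,\Lambda'$ and $\rho$ be as in Definition~\ref{def:gibbs}, and let
$h\in C_c^\infty(\Lambda)$. By the Cameron--Martin formula, (3) holds for all
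$\Bc_{\Lambda'}$-measurable $F$ if and only if $\Psi=e^{V_\Lambda}\rho$ satisfies
$\Psi(\phi+h)=\Psi(\phi)$ for $\gamma$-almost every $\phi$. A
$\Bc_{\Lambda^c}$-measurable function has this property, and $\Lambda'$ is
arbitrary, so (4) implies (3).

For the converse, choose $h_i\in C_c^\infty(\Lambda)$ forming an orthonormal basis
of $H_0^1(\Lambda)$ for the inner product $\langle\cdot,A\,\cdot\rangle$. The
orthogonal complement of $\{Ah_i\}$ in $H^{-1}$ consists of the distributions
supported in $\Lambda^c$. So under $\gamma$ the variables
$\xi_i=\langle\phi,Ah_i\rangle$ are independent of each other and of
$\Bc_{\Lambda^c}$, and together with $\Bc_{\Lambda^c}$ they generate the whole
$\sigma$-algebra. A shift by a multiple of $h_i$ changes only $\xi_i$. Thus (3)
implies that $\Psi$ does not depend on $\xi_1,\dots,\xi_m$, for any $m$. By
Kolmogorov's zero-one law, applied conditionally on $\Bc_{\Lambda^c}$, $\Psi$ is
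$\Bc_{\Lambda^c}$-measurable.
\end{proof}

\subsection{Reversibility}

\begin{proposition}\label{prop:rev}
Every $\nu\in\Gc$ is invariant. If a solution satisfies $\nu_{t_0}\in\Gc$ for one
$t_0>0$, then it is stationary and reversible on $[t_0,\infty)$.
\end{proposition}
\begin{proof}[Proof of Proposition~\ref{prop:rev}]
Let $\phi_0$ be any $\mathcal F_0$-measurable variable with law $\nu$. Choose an
$L^2$-orthonormal sequence $(e_i)$ in $C_c^\infty$ whose span is dense in the
Schwartz space. For each $m$, let $\phi^m_t=\phi_0^\perp+\sum_{i\le m}a_i(t)e_i$
start from $\phi_0$ and solve
\begin{equation}\label{eq:fibre}
 d\langle\phi^m_t,e_i\rangle=-\beta_{e_i}(\phi^m_t)\,dt
 +\sqrt2\,d\langle W_t,e_i\rangle,\qquad i\le m .
\end{equation}
Given $\phi_0^\perp$, this is the Langevin diffusion of the confining polynomial
$a\mapsto U_{a\cdot e}(\phi_0^\perp)$. By Lemma~\ref{lem:DLR}(2), it starts in
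equilibrium. So $\phi^m$ is stationary and reversible, with law $\nu$ at each
time.

Since $\beta_{e_i}\in L^2(\nu)$, the coordinate processes
$(\langle\phi^m,e_i\rangle)_{i\ge1}$ are tight in $C(\R_+)^{\mathbb N}$. Take a
limit in law along a subsequence, jointly with $(\phi_0,W)$. The coordinates
determine a tempered distribution, so the limit defines a stationary reversible
process $\widetilde\phi$ with law $\nu$ at each time. The process $W$ remains a
Wiener process for the joint filtration. Each $\beta_{e_i}$ is a limit in
$L^2(\nu)$ of bounded continuous functions of finitely many coordinates. As all
the one-time laws equal $\nu$, the error in this approximation is uniform in $m$.
Hence $\widetilde\phi$ satisfies \eqref{eq:fibre} for every $i$.

Put $G_s=\wick{\nabla P(\widetilde\phi_s)}$. Since $\nu$ is tempered,
$\sup_z\langle z\rangle^{-1}([G_s]_z+[\widetilde\phi_s]_z)$ is almost surely in
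$L^p_{\rm loc}(ds)$ for every $p$. The equations \eqref{eq:fibre} therefore extend
to all Schwartz test functions, and
\[
 \widetilde\phi_t-Z_t=e^{-tA}(\phi_0-Z_0)-\int_0^te^{-(t-s)A}G_s\,ds .
\]
By \eqref{eq:heat3}, the right side has the regularity required in
Definition~\ref{def:sol}. So $\widetilde\phi$ is a solution and $\nu$ is invariant.

For the second statement, move the origin of time to $t_0$ and take for $\phi_0$
the value of the given solution. Then $\phi_0-Z_0$ satisfies the hypothesis of
Proposition~\ref{prop:approx}, and $\widetilde\phi-Z$ has the required regularity
up to time $0$. By that proposition, $\phi$ and $\widetilde\phi$ have the same law.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\nu$ be invariant. It is tempered by Proposition~\ref{prop:moments}, and it is
locally absolutely continuous with respect to $\gamma$ by
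Corollary~\ref{cor:entropy}. Letting $T\to\infty$ in \eqref{eq:rate} gives
$D_\nu(F,h)=0$ for all $F$ and $h$. By Lemma~\ref{lem:DLR}, $\nu\in\Gc$. The
remaining assertions are contained in Proposition~\ref{prop:rev}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Only \eqref{eq:occupation} is left. Let $\Kc$ be the set of probability measures
which satisfy \eqref{eq:entropyCont} for all $R\in\mathbb N$, as well as the bounds
on Wick powers in Proposition~\ref{prop:moments} with $t_0=1$. It contains $\nu_t$
for every solution and every $t\ge3$. It is tight, because
$\mathcal C^{-\kappa}_{\rm loc}$ embeds compactly in $H^{-1}_{\rm loc}$.

Suppose that $\nu^m\in\Kc$ converge weakly to $\nu$. The entropy bound passes to
$\nu$. It also makes the densities of the $\nu^m$ on $\Bc_\Lambda$ uniformly
integrable, so they converge weakly in $L^1(\gamma)$. Thus integrals of bounded
$\Bc_\Lambda$-measurable functions converge. By truncation and the moment bounds,
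$\nu\in\Kc$ and $D_{\nu^m}(F,h)\to D_\nu(F,h)$. So $\Kc$ is compact, and each map
$\nu\mapsto D_\nu(F,h)$ is continuous on it.

By Lemma~\ref{lem:DLR}, these maps have no common zero on the compact set
$\Kc\setminus O$. Hence there are finitely many pairs $(F_i,h_i)$ and a $\delta>0$
such that $\sum_i|D_\nu(F_i,h_i)|^2\ge\delta$ on $\Kc\setminus O$. Markov's
inequality and \eqref{eq:rate} give \eqref{eq:occupation} for large $T$, and
increasing $C_O$ covers all $T\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Solutions exist by Proposition~\ref{prop:approx}. If $\Gc$ were empty,
\eqref{eq:occupation} with $O=\emptyset$ would be false for large $T$. The
statement on uniqueness follows from Theorem~\ref{thm:main}, and the convergence
from \eqref{eq:occupation} with $O=\{d(\cdot,\Gc)<\delta\}$. If $\nu_t$ is
periodic, then $D_{\nu_t}(F,h)$ is continuous and periodic in $t$, so it vanishes
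identically by \eqref{eq:rate}. Thus $\nu_t\in\Gc$ for all $t$, and $\nu_t$ is
constant by Proposition~\ref{prop:rev}.
\end{proof}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:rate} leaves room for an exceptional set of times of density
zero. We have not shown that $d(\nu_t,\Gc)\to0$ along every sequence of times, and
we do not claim that the logarithmic rate is optimal.

The proof does not extend to $\Phi^4_3$, for two separate reasons. That measure is
locally singular with respect to the free field, so
Proposition~\ref{prop:entropy} fails. Even with a suitable reference measure, an
entropy of order $R^3$ would not force the sum in Proposition~\ref{prop:decay} to
diverge.

In two dimensions, on the other hand, the flux inequality uses only the
nearest-neighbor Gaussian coupling. The particular interaction enters the
estimates through Propositions~\ref{prop:moments} and~\ref{prop:approx}, and the
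time shift only needs a drift of regularity above $-1$. We therefore expect the
argument to adapt to the sine-Gordon model with $\beta^2<4\pi$.

\appendix

\section{Lattice Wick powers}\label{app:gauss}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
By joint stationarity we may fix $t$. Let $p^\eps_s(x,\cdot)$ be the heat kernel
of $\T_\eps$, viewed as a function on $[-\eps^{-1},\eps^{-1})^2$ and extended by
zero, and let $p^0_s$ be the heat kernel of the plane. For $\eps'\in\{0,\eps\}$,
the covariance of corresponding components of $Z^\eps_t(x)$ and $Z^{\eps'}_t(y)$ is
\[
 G_{\eps,\eps'}(x,y)=2\int_0^\infty e^{-2s}\pi_s(x,y)\,ds,\qquad
 \pi_s(x,y)=\int p_s^\eps(x,w)p_s^{\eps'}(y,w)\,dw .
\]
Let $S$ be a fixed square inside the fundamental domain. We have
$0\le\pi_s\lesssim1+s^{-1}$ and $\int_S\pi_s(x,y)\,dy\le1$. Hence
$\|\pi_s(x,\cdot)\|_{L^q(S)}\lesssim(1+s^{-1})^{1-1/q}$, which is integrable
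against $e^{-2s}$ for $1\le q<\infty$. It follows that
\begin{equation}\label{eq:G}
 \sup_x\|G_{\eps,\eps'}(x,\cdot)\|_{L^q(S)}\lesssim_q1 .
\end{equation}
By the local limit theorem and dominated convergence, $G_{\eps,\eps}$ and
$G_{\eps,0}$ converge to $G_{0,0}$ in every $L^q(S\times S)$. The convergence
statement now follows from Wick's formula
\[
 \EE\langle Y^\eps_k,\psi\rangle\langle Y_k^{\eps'},\psi\rangle
 =k!\iint\psi(x)\psi(y)\,G_{\eps,\eps'}(x,y)^{|k|}\,dx\,dy .
\]

For $\eps=0$ the moment bound was recalled in Section~\ref{sec:main}. Let $\eps>0$;
by translation invariance we may take $z=0$. Let $Y_Q$ be the mean of $Y=Y_k^\eps$
over a dyadic square $Q\subset B_0$ of side $2^{-i}$, $i\ge0$. Wick's formula,
H\"older's inequality and \eqref{eq:G} give $\EE Y_Q^2\lesssim2^{i\kappa}$. Put
$M=\sup_Q2^{-i\kappa}|Y_Q|$. By Gaussian hypercontractivity,
$\EE M^p\lesssim\sum_i4^i2^{-i\kappa p/2}$, which is finite for $p>4/\kappa$.

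Let $\Pi_i$ denote averaging over the dyadic squares of side $2^{-i}$. The
Poincar\'e inequality gives
$\|(\Pi_{i+1}-\Pi_i)\psi\|_{L^1}\lesssim2^{-i}\|\nabla\psi\|_{L^1}$. Choose $j$
with $2^{-j}\le r<2^{1-j}$, and expand
$\psi=\Pi_j\psi+\sum_{i\ge j}(\Pi_{i+1}-\Pi_i)\psi$. Then
\[
 |\langle Y,\psi\rangle|\lesssim M\Big(2^{j\kappa}\|\psi\|_{L^1}
 +\sum_{i\ge j}2^{i(\kappa-1)}\|\nabla\psi\|_{L^1}\Big),
\]
so that $[Y]_0\lesssim M$.
\end{proof}

\section{A priori bounds, uniqueness and convergence}\label{app:pde}

By \eqref{eq:binom}, equation \eqref{eq:v} can be written, on the plane or on the
lattice, as
\begin{equation}\label{eq:vq}
 (\partial_t-\Delta)v=-\nabla P_*(v)-\sum_{|k|\le n}q_k(v)Y_k ,
\end{equation}
where $Y_0=1$ and each $q_k$ is an $\R^N$-valued polynomial of degree at most
$n-1$. Set $\sigma=2/(n-1)=4\kappa$ and
\[
 \Mc=|v|^{\frac1\sigma}+|\nabla v|^{\frac1{1+\sigma}},\qquad
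 K=1+\sum_k\sup_z\langle z\rangle^{-1}\big\|[Y_k]_z\big\|_{L^{2/\kappa}(0,1)} .
\]
We will repeatedly use the following fact, which is seen by bounding a supremum
by a sum. If all moments of the variables $X_z$ are bounded uniformly in $z$, then
$\sup_z\langle z\rangle^{-\delta}|X_z|$ has all moments, for every $\delta>0$. In
particular, all moments of $K$ are bounded uniformly in $\eps$.

The next proof combines a maximum principle, as in Moinat and Weber
\cite{MoW20}, with a choice of scale in the spirit of Pol\'a\v{c}ik, Quittner and
Souplet \cite{PQS07}.

\begin{lemma}\label{lem:apriori}
Let $v$ be a continuous solution of \eqref{eq:vq} on $[0,1]$, on $\R^2$ or on
$\eps\Z^2$, such that $\Mc$ grows at most polynomially in $x$, uniformly in $t$.
Put $S_0=\sup_xe^{-|x|}\Mc(0,x)$. Then
\[
 \text{\rm(i)}\ \ \sup_{t,x}\sqrt t\,e^{-|x|}\Mc(t,x)\lesssim K^{n-1},\qquad
 \text{\rm(ii)}\ \ \sup_{t,x}e^{-|x|}\Mc(t,x)\lesssim K^{n-1}+S_0 .
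\]
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{lem:apriori}]
Let $S$ be the supremum in question, which is finite. Choose $(t_0,x_0)$ at which
the weighted quantity is at least $S/2$, and put $r=1/\Mc(t_0,x_0)$. Then
\begin{equation}\label{eq:lower}
 r\le2e^{-|x_0|}/S\qquad\text{and}\qquad
 r^\sigma(|v|+r|\nabla v|)(t_0,x_0)\gtrsim1 .
\end{equation}
In case (i), also $t_0\ge S^2r^2/4$. Let $\lambda\ge2$ be a constant to be chosen,
and let $t_1=(t_0-\lambda r^2)_+$. We may assume $S^2\ge8\lambda$. Then $r\le1$,
and $t_1\ge t_0/2$ in case (i). In both cases the choice of $(t_0,x_0)$ gives
\begin{equation}\label{eq:upper}
 |v|\lesssim r^{-\sigma},\qquad|\nabla v|\lesssim r^{-\sigma-1}
 \qquad\text{for }t\in[t_1,t_0],\ |x-x_0|\le5 .
\end{equation}
Here and below, constants depend on $\lambda$ only when indicated.

Let $z$ be an integer point closest to $x_0$. Let $0\le\chi\le1$ be a smooth cutoff
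which is supported in $B_z$ and equals $1$ on $z+[-1,1]^2$. Put $y=\chi v$ and
\[
 u_t=-\int_{t_1}^te^{(t-s)\Delta}
 \Big([\Delta,\chi]v_s+\sum_k\chi q_k(v_s)Y_k(s)\Big)ds .
\]
By \eqref{eq:upper}, the commutator is $O(r^{-\sigma-1})$, while
$|\chi q_k(v)|\lesssim r^{-2}$ and $|\nabla(\chi q_k(v))|\lesssim r^{-3}$. For
$i\in\{0,1\}$, H\"older's inequality gives
\[
 \int_{t_1}^t(t-s)^{-\frac{i+\kappa}2}[Y_k(s)]_z\,ds
 \lesssim_\lambda K\langle z\rangle r^{2-i-2\kappa}.
\]
Hence \eqref{eq:heat1} and \eqref{eq:lower} show that
\begin{equation}\label{eq:eta}
 \eta:=r^\sigma\sup_{[t_1,t_0]}\big(\|u\|_\infty+r\|\nabla u\|_\infty\big)
 \lesssim_\lambda r+K\langle z\rangle r^{\sigma/2}\lesssim KS^{-\sigma/2}.
\end{equation}

The function $w=y-u$ vanishes at spatial infinity and is a classical solution of
\begin{equation}\label{eq:w}
 (\partial_t-\Delta)w=-\chi\nabla P_*(v).
\end{equation}
Euler's identity and the positivity of $P_*$ give
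$w\cdot\nabla P_*(v)\ge|v|^n(c|y|-C|u|)$, and $\chi|v|^n\ge|y|^n$. Also
$\Delta|w|^2\ge2w\cdot\Delta w$, on the plane and on the lattice. For a large
constant $C_1$, it follows that
\[
 (\partial_t-\Delta)|w|^2\le-c'|w|^{n+1}
 \qquad\text{wherever }|w|\ge C_1\eta r^{-\sigma}.
\]
Comparison with the ordinary differential equation yields
\begin{equation}\label{eq:ode}
 \|w_t\|_\infty+\|y_t\|_\infty\lesssim\eta r^{-\sigma}
 +\min\big\{(t-t_1)^{-\sigma/2},\|y_{t_1}\|_\infty\big\}.
\end{equation}
By \eqref{eq:upper}, the right side of \eqref{eq:w} is $O(r^{-2}|y|)$.

If $t_0\ge\lambda r^2$, we use the first term in the minimum, and estimate
$\nabla w_{t_0}$ by Duhamel's formula on $[t_0-r^2,t_0]$. This gives
\[
 r^\sigma(|v|+r|\nabla v|)(t_0,x_0)\lesssim\lambda^{-\sigma/2}+\eta .
\]
Fix $\lambda$ so large that this and \eqref{eq:lower} force $\eta\gtrsim1$. Then
\eqref{eq:eta} gives $S\lesssim K^{2/\sigma}=K^{n-1}$.

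If $t_0<\lambda r^2$, we are in case (ii) and $t_1=0$. Near $x_0$ we have
$\Mc(0,\cdot)\lesssim S_0/(Sr)$, so
$r^\sigma(\|y_0\|_\infty+r\|\nabla y_0\|_\infty)\lesssim(S_0/S)^\sigma$. The second
term in the minimum in \eqref{eq:ode}, Duhamel's formula on $[0,t_0]$ and
\eqref{eq:lower} give $1\lesssim_\lambda(S_0/S)^\sigma+\eta$. Thus
$S\lesssim S_0+K^{n-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
Apply Lemma~\ref{lem:apriori}(i), centered at $z$, on the unit time interval which
starts at $t-\frac12\min\{t_0,1\}$. This bounds the moments of $\|v_t\|_z$. The
bound on Wick powers follows from \eqref{eq:binom}, \eqref{eq:product} and
Proposition~\ref{prop:gauss}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
\emph{Uniqueness.} We use a time-dependent weight, as in Hairer and Labb\'e
\cite{HL15}. It is enough to work pathwise on $[0,1]$ and then iterate. Almost
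surely, $\|v_0\|_z$ grows more slowly than any positive power of
$\langle z\rangle$, and $\sup_z\langle z\rangle^{-\delta}[Y_k]_z\in L^p(0,1)$ for
all $\delta>0$ and $p$. By Lemma~\ref{lem:apriori}(ii), centered at $z$, the
quantity $\sup_{t\le1}\|v_t\|_z$ also grows more slowly than any positive power,
for every solution. The difference $w$ of two solutions therefore satisfies
$w_0=0$ and $(\partial_t-\Delta)w=G$, where
\[
 [G_s]_z\le b(s)\langle z\rangle^{1/8}\|w_s\|_z
 \qquad\text{with }b\in\bigcap_{p<\infty}L^p(0,1).
\]
The function $\Theta(t)=\sup_ze^{-(1+t)|z|}\|w_t\|_z$ is bounded. From
\eqref{eq:heat3}, $\kappa\le\frac14$ and
$\langle z\rangle^{1/8}e^{-(t-s)|z|}\lesssim(t-s)^{-1/8}$, we get
\[
 \Theta(t)\lesssim\int_0^t(t-s)^{-3/4}\,b(s)\,\Theta(s)\,ds .
\]
The inequalities of H\"older and Gr\"onwall give $\Theta=0$.

\emph{Existence and convergence.} Let $\chi$ be smooth, supported in $(-1,1)^2$ and
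equal to $1$ near the origin. Start the lattice equation from
$v^\eps_0(x)=\chi(\eps x)v_0(x)$, extended periodically. Fix $T$, and put
\[
 \Xi_\eps=\sup_z\langle z\rangle^{-1}\Big(\sup_{t\le T}\|v^\eps_t\|_z
 +\sum_k\big\|[Y^\eps_k]_z\big\|_{L^2(0,T)}\Big).
\]
By Proposition~\ref{prop:gauss} and Lemma~\ref{lem:apriori}(ii), the moments of
$\Xi_\eps$ are bounded uniformly in $\eps$. Any sequence $\eps\to0$ has a
subsequence along which, almost surely, $Y_k^\eps\to Y_k$ against a countable dense
set of space-time test functions. Fix a realization for which this holds, and any
further subsequence along which $\Xi_\eps$ is bounded. Such a further subsequence
exists almost surely, by Fatou's lemma.

Along it, $v^\eps$ and $\nabla v^\eps$ are locally bounded. By \eqref{eq:vq}, the
functions $t\mapsto\langle v_t^\eps,\psi\rangle$ are equicontinuous for each
$\psi\in C_c^\infty$. So $(v^\eps)$ is relatively compact for locally uniform
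convergence. Any limit point $v$ is continuous, with $|v|+|\nabla v|$ of at most
linear growth. To pass to the limit in the products, put
$a^\eps=\psi q_k(v^\eps)$. Let $a$ be a smooth function which is uniformly close to
$\psi q_k(v)$, with a Lipschitz bound in space and a support that do not depend on
the accuracy. By \eqref{eq:neg}, for every $r\in(0,1]$,
\begin{equation}\label{eq:prodconv}
 \limsup_{\eps\to0}\Big|\int_0^T\langle Y^\eps_k,a^\eps-a\rangle\,dt\Big|
 \le C\big(r^{-\kappa}\|\psi q_k(v)-a\|_\infty+r^{1-\kappa}\big),
\end{equation}
and the same bound holds for $\int_0^T\langle Y_k,\psi q_k(v)-a\rangle\,dt$. Let $a$
tend to $\psi q_k(v)$, and then let $r\to0$. This shows that $v$ solves
\eqref{eq:vq} on the plane.

By uniqueness, all these limit points coincide. Hence, along the first subsequence
and for every $M$, $\mathbf 1_{\{\Xi_\eps\le M\}}(v^\eps-v)\to0$ locally uniformly,
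almost surely. Since $(\Xi_\eps)$ is tight, $v^\eps\to v$ locally uniformly in
probability. In particular, $v$ is adapted and its law is determined by that of
$(v_0,W)$.

Finally, fix $t>0$. Repeating the argument for \eqref{eq:prodconv} at this fixed
time, and using \eqref{eq:binom}, we find that
$\langle\wick{(\phi^\eps_t)^k},\psi\rangle\to\langle\wick{\phi_t^k},\psi\rangle$ in
probability. Proposition~\ref{prop:moments} upgrades this to convergence in
$L^p(\Omega)$.
\end{proof}

\end{document}
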